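\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\tv}{{\textsc{tv}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[Ising dynamics in the Hamiltonian limit]{Ising dynamics in the Hamiltonian limit:\\ polynomial mixing at every temperature}
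\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the Ising model is conjectured to mix in polynomial time, in every dimension and at every temperature, once the boundary condition selects a phase. Existing approaches rest on detailed information about interfaces or critical crossings. In three dimensions such information is not available near the critical point.

We prove polynomial bounds for the Hamiltonian limit of the Ising model, in which one coordinate is continuous. This limit is also the path integral of the transverse-field Ising model. Our main result is that if the two ends of the continuous direction carry opposite boundary conditions, then the dynamics mixes in polynomial time on every graph, for all ferromagnetic couplings and all external fields. In particular this holds for cubes of any dimension at every temperature, the critical one included. The proof slides a second copy of the dynamics across the box, too slowly for the motion to be detected, and uses no decay of correlations. We deduce that in all dimensions $d\ge3$ and at all temperatures, a plus boundary erases a minus droplet in polynomial time, and gives polynomial mixing in polynomially elongated boxes.

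As an application on general graphs, we obtain a polynomial-time classical algorithm for the ground-state energy of the ferromagnetic transverse-field Ising model with longitudinal fields of arbitrary signs. The corresponding thermal problem is \#BIS-hard.
\end{abstract}

\maketitle

\section{Introduction}

At low temperatures, Glauber dynamics for the Ising model needs exponential time to pass between the plus and minus phases. One expects this to be its only exponential slowdown. Gheissari and Sinclair~\cite{GS} showed that a random ground-state initialization avoids the bottleneck on the torus, and reduced the resulting mixing time to that of a box with plus boundary condition. The same quantity is the input to the phase-ordering theorem of Gheissari and Sly~\cite{GSly}. It is a long-standing conjecture that it is polynomial in the side length, in every dimension and at every temperature.

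The difficulty is to show that an interface can be moved across the box in polynomial time. In two dimensions this has been approached through precise estimates on the fluctuations of the interface~\cite{MT,LMST,GG}. In three dimensions, very little is known about interfaces close to the critical temperature. The situation at the critical point is similar: the polynomial bound in two dimensions~\cite{LS} rests on planar crossing estimates.

In this paper we show that no such information is needed when one of the coordinates is continuous. The model is the \emph{Hamiltonian limit} of the Ising model, also called the space-time Ising model~\cite{BG}. Let $V$ be a set of $n$ vertices, with couplings $J_{uv}=J_{vu}\ge0$ (and $J_{vv}=0$), fields $h_v\in\R$ and rates $\Gamma_v>0$. For $x\in\{\pm1\}^V$ put
\[
F(x)=\sum_{\{u,v\}}J_{uv}x_ux_v+\sum_v h_vx_v .
\]
A configuration on $V\times[0,\ell]$ assigns to each vertex a \emph{line}, that is, a $\{\pm1\}$-valued step function $\sigma_v$ on $[0,\ell]$. Its jumps are called \emph{kinks}, and $N(\sigma_v)$ is their number. Given \emph{ends} $\sigma(0)=\xi$ and $\sigma(\ell)=\xi'$ in $\{\pm1\}^V$, the Gibbs distribution is
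\begin{equation}\label{eq:gibbs}
\pi^{\xi\xi'}(d\sigma)=\frac1{\cZ^{\xi\xi'}}\exp\Big(\int_0^\ell F(\sigma(s))\,ds\Big)\prod_v\Gamma_v^{N(\sigma_v)}\,d\sigma ,
\end{equation}
where $d\sigma$ is Lebesgue measure on the ordered positions of the kinks of each line. We write $+$ and $-$ for the constant ends, and call the choice $(\xi,\xi')=(-,+)$ a \emph{wall}. The measure~\eqref{eq:gibbs} is the limit, as $\eta\to0$, of the Ising model on $V\times\eta\Z$ with couplings $\eta J_{uv}$ and fields $\eta h_v$ within each layer, and couplings $\frac12\log\frac1{\eta\Gamma_v}$ between consecutive layers.

In one step of the \emph{Glauber dynamics}~\cite{KRSZ,MW}, a uniformly random vertex is chosen and its line is redrawn from its conditional distribution given the other lines. The mixing time $\tmix(\epsilon)$ is the number of steps needed to come within total variation distance $\epsilon$ of~\eqref{eq:gibbs} from the worst initialization, and $\tmix=\tmix(1/4)$.

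The $d$-dimensional model has $V=\Lambda_L=\{1,\dots,L\}^{d-1}$, rates $\Gamma_v=1$, and $J_{uv}=\lambda$ for nearest neighbors. The parameter $\lambda$ plays the role of inverse temperature, and there is a phase transition at some $\lambda_c(d)\in(0,\infty)$~\cite{BG}. The \emph{plus lateral boundary condition} is obtained by letting $h_v$ be $\lambda$ times the number of neighbors of $v$ outside $\Lambda_L$. We write $\pi^+$ for the infinite-volume plus phase.

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and any $\lambda>0$. Consider the Glauber dynamics on $\Lambda_L\times[0,\ell]$ with plus lateral boundary condition. There is an exponent $C$, depending only on $d$, such that the following hold for all large $L$.
\begin{enumerate}[\upshape(a)]
\item In the cube $\ell=L$ with ends $(-,+)$, the mixing time is $O(L^{2d+2}\log L)$.
\item If $d\ge3$, the ends are $(+,+)$ and $\ell\ge L^{13(d-1)}$, the mixing time is at most $\ell^C$.
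\item If $d\ge3$, the ends are $(+,+)$ and $\ell=L$, then from every initialization, for every $t\ge L^C$ and every increasing $f$ with values in $[0,1]$,
\[
\E[f(X_t)]\ge\pi^+[f]-e^{-L}.
\]
If in addition the plus phase has a mass gap, the mixing time is at most $L^C$.
\end{enumerate}
\end{theorem}

The theorem includes $\lambda=\lambda_c(d)$. We are not aware of an earlier polynomial mixing bound at the critical point of a model in the three-dimensional Ising universality class. The first assertion of (c) says that a minus droplet of side $L$ is erased in polynomial time. The mass gap is defined after Theorem~\ref{thm:gap}. Nothing essential depends on updating whole lines: the mixing bounds also bound the relaxation time of a dynamics that updates segments of length two (Appendix~\ref{app:local}).

\begin{remark}\label{rem:limits}
Two limitations should be stated. We prove nothing about the isotropic model on $\Z^d$, since the continuous direction is essential to our argument. Also, for cubes with plus boundary on every face, mixing in total variation is conditional on the mass gap. All the other assertions of Theorem~\ref{thm:main} are unconditional.
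\end{remark}

\subsection{Proof approach}
Our main tool makes no reference to the lattice or to the temperature. Throughout, we write
\begin{equation}\label{eq:params}
K=\max_v\Big(\Gamma_v+|h_v|+\sum_uJ_{uv}\Big),\qquad R=2+K\ell,\qquad \gamma=\min_v\Gamma_v .
\end{equation}

\begin{theorem}\label{thm:wall}
There is an absolute constant $C$ such that, for all $V$ and $\ell$, all couplings $J\ge0$, all rates $\Gamma>0$ and all fields $h\in\R^V$, the Glauber dynamics with ends $(-,+)$ satisfies
\[
\tmix(\epsilon)\le Cn^2R^4\log(nR/\epsilon).
\]
\end{theorem}

The proof starts from a simple observation. Extend every line by $-1$ to the left of its interval and by $+1$ to the right. Then the \emph{lowest} configuration on $[0,\ell]$ is also the \emph{highest} configuration on $[\ell,2\ell]$. We start two chains from it. The first runs on $[0,\ell]$. The second runs on an interval that slides slowly from $[\ell,2\ell]$ to $[0,\ell]$. By monotonicity, the second chain stays below the first.

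Viewed from the moving frame, the second chain differs from the true dynamics only in that each update sees the other lines slightly displaced. A displacement of order $\delta$ costs relative entropy of order $\delta^2$ per step, while the slide takes $\ell/\delta$ steps. For small $\delta$ the second chain is therefore close in law to the true dynamics started from the highest configuration. So the chain from the bottom essentially dominates the chain from the top, and this forces mixing.

To pass from a wall to plus ends we need one equilibrium quantity. The measure~\eqref{eq:gibbs} is the path integral of the transverse-field Ising Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{\{u,v\}}J_{uv}\sZ_u\sZ_v-\sum_vh_v\sZ_v-\sum_v\Gamma_v\sX_v ,
\end{equation}
where $\sX_v,\sZ_v$ are Pauli matrices. Let $\Delta$ be the difference between its two lowest eigenvalues. Then $1/\Delta$ is the correlation length in the continuous direction.

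\begin{theorem}\label{thm:plus}
There is an absolute constant $C$ such that, if $h\ge0$ and $\Delta\ell\ge24\log(nR)$, then the Glauber dynamics with ends $(+,+)$ satisfies $\tmix\le\big(nR\log(eK/\gamma)\big)^C$.
\end{theorem}

The last ingredient is a polynomial lower bound on $\Delta$ at every temperature. Let $\Delta_L^+$ be its value for $\Lambda_L$ with plus lateral boundary condition.

\begin{theorem}\label{thm:gap}
For every $d\ge3$ and $\lambda>0$ there is $c>0$ such that $\Delta_L^+\ge cL^{-12(d-1)}$ for all $L$.
\end{theorem}

We say that the plus phase has a \emph{mass gap} if $\inf_L\Delta^+_L>0$. This plays the role that weak spatial mixing within a phase plays in~\cite{GS}. For large $\lambda$ it follows from contour expansions~\cite{BKU}. It is expected for all $\lambda\neq\lambda_c$, and its analogue on $\Z^d$ is known throughout the low-temperature regime~\cite{DGR}.

\subsection{Quantum ferromagnets in arbitrary fields}
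Theorem~\ref{thm:wall} allows fields of both signs. The model can then have exponentially many metastable phases, and no initialization is obviously the right one. The theorem says that if the two extreme states are placed at the two ends, the dynamics finds the correct phase between them. This has the following algorithmic consequence.

\begin{theorem}\label{thm:energy}
There is a randomized algorithm that, given~\eqref{eq:H} with $J\ge0$ and arbitrary $h_v$ and $\Gamma_v$, computes its lowest eigenvalue to within $\pm\epsilon$ with probability at least $3/4$. Its running time is polynomial in the input length and in $K/\epsilon$, where $K$ is defined using $|\Gamma_v|$. If all $\Gamma_v>0$, one can also
\begin{enumerate}[\upshape(a)]
\item approximate $\cZ^{-+}=\langle-|e^{-\ell H}|+\rangle$ within a factor $1\pm\epsilon$, in time polynomial in the input length, $K\ell$ and $1/\epsilon$;
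\item given a lower bound $\Delta_0\le\Delta$, sample within total variation distance $\epsilon$ from the distribution $\psi(x)^2$ of the ground state $\psi$, in time polynomial in the input length, $K/\Delta_0$ and $1/\epsilon$.
\end{enumerate}
\end{theorem}

The statement about the eigenvalue makes no assumption on the gap. By flipping the spins on one side, it also covers antiferromagnets on bipartite graphs. If the couplings may have both signs, the problem is StoqMA-complete~\cite{BH}. For ferromagnets without longitudinal fields, a polynomial-time algorithm was given by Bravyi~\cite{Bravyi}; see also~\cite{BGo}. Those algorithms approximate $\operatorname{Tr}e^{-\beta H}$. With fields of both signs that route is blocked, since already for $\Gamma=0$ the trace is as hard to approximate as the number of independent sets in a bipartite graph (\#BIS)~\cite{GJ}. Liu and Yin~\cite{LY} recently gave an algorithm for \#BIS with running time $\exp(\widetilde O(n^{1/3}))$. Theorem~\ref{thm:energy} shows that the ground state avoids this obstacle.

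\subsection{Possible extensions}
The main question left by this work is whether the sliding argument has a counterpart on $\Z^d$. There the smallest translation is a full lattice step, which is far from undetectable. Theorem~\ref{thm:wall} cannot carry over for all interlayer couplings, because when these vanish each layer is an arbitrary Ising model. One would also like to remove the condition $\Delta\ell\ge24\log(nR)$ from Theorem~\ref{thm:plus}, which would make the last assertion of Theorem~\ref{thm:main} unconditional. Finally, the random-cluster model with one free end and one wired end has the same monotone structure as a wall, and offers a possible route to quantum Potts models. We have not tried to optimize any exponent.

\subsection{Related work}
On $\Z^2$, the mixing time with plus boundary was bounded by $\exp(L^\epsilon)$ in~\cite{MT} and quasi-polynomially in~\cite{LMST}. Ganguly and Gheissari~\cite{GG} recently obtained a polynomial bound at low temperature. The use of a box with one minus side as a step towards the plus boundary comes from this line of work. For $d\ge3$, the best published bound that we know of is $\exp(L^{d-2+o(1)})$, at very low temperature~\cite{Sugimine}. At criticality, polynomial bounds are known for $d=2$~\cite{LS} and $d\ge5$~\cite{BD}. Mixing from ground states on random regular graphs has been extended to the whole low-temperature regime by Galanis and \v Stefankovi\v c~\cite{GaSt}. The combination of annealing and monotonicity in our Section~\ref{sec:anneal} is the one used there, building on~\cite{HMRW}.

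For the path-integral dynamics, rapid mixing was known on trees~\cite{MW}, at high quantum temperature~\cite{CS}, and for one-dimensional chains at logarithmic inverse temperature~\cite{CH}. For general stoquastic Hamiltonians it can fail even in the presence of a gap~\cite{Hastings}.

The proof of Theorem~\ref{thm:wall} is a stochastic version of the sliding method, which Berestycki and Nirenberg~\cite{BN} used to prove uniqueness for elliptic equations. Their strong maximum principle is replaced by a coupling by change of measure, in the spirit of~\cite{ATW}. That a seeded boundary in an extra direction can remove metastability is familiar from spatial coupling in coding theory~\cite{KRU,HMU}. As $\Gamma\to0$, each line in a wall has a single kink, and the log-density of the kink positions is the Lov\'asz extension of $F$~\cite{Lovasz}, which is concave. Theorem~\ref{thm:wall} can thus be seen as an extension of the convexity behind submodular minimization. The proof of Theorem~\ref{thm:gap} combines the infrared bound~\cite{FSS,DLS,Bj} with the surface tension argument of Lebowitz and Pfister~\cite{LP}.

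\par\medskip\noindent
{\bf Outline of paper.}
Section~\ref{sec:prelim} collects basic facts about the model and the dynamics. We prove Theorem~\ref{thm:wall} in Section~\ref{sec:wall} and Theorem~\ref{thm:plus} in Section~\ref{sec:plus}. Section~\ref{sec:gap} contains the proofs of Theorems~\ref{thm:gap} and~\ref{thm:main}. Theorem~\ref{thm:energy} is proved in Section~\ref{sec:energy}, which depends only on Sections~\ref{sec:prelim} and~\ref{sec:wall}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Configurations}
We regard a line as a right-continuous function $\R\to\{\pm1\}$ with finitely many kinks. A configuration on $[a,b]$ with ends $\xi,\xi'$ equals $\xi$ on $(-\infty,a)$ and $\xi'$ on $[b,\infty)$. We allow kinks at $a$ and $b$, although they have probability zero under the Gibbs distribution $\pi^{\xi\xi'}_{[a,b]}$. When the interval is not indicated, it is $[0,\ell]$.

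Configurations are ordered pointwise, and $\preceq$ denotes stochastic domination. The configurations that are constant on $V\times[a,b)$ are the largest and the smallest, and we denote them by $\top$ and $\bot$. For increasing $f$ we put $\osc f=f(\top)-f(\bot)$. The magnetization is
\[
M(\sigma)=\sum_v\int_0^\ell\sigma_v(s)\,ds .
\]

\subsection{The transfer operator}
Expanding $e^{-\ell H}$ in powers of the $\Gamma_v$ gives $\cZ^{\xi\xi'}=\langle\xi|e^{-\ell H}|\xi'\rangle$. By the Perron--Frobenius theorem, the lowest eigenvalue $E_0$ of $H$ is simple and has a positive unit eigenvector $\psi$. The spectral theorem gives
\begin{equation}\label{eq:spectral}
\big|e^{sE_0}\langle x|e^{-sH}|y\rangle-\psi(x)\psi(y)\big|\le e^{-\Delta s}.
\end{equation}
The \emph{ground-state process} $\pi_\infty$ is the law of the stationary reversible Markov chain $(\sigma(s))_{s\in\R}$ on $\{\pm1\}^V$ with transition probabilities $e^{sE_0}\langle x|e^{-sH}|y\rangle\psi(y)/\psi(x)$. It is the limit of the Gibbs distributions on $[-B,B]$ as $B\to\infty$, for any ends, including free ones. Given $\sigma(a)=\xi$ and $\sigma(b)=\xi'$, its law on $[a,b]$ is $\pi^{\xi\xi'}_{[a,b]}$. We write
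\begin{equation}\label{eq:G}
G_{uv}(s)=\Cov_{\pi_\infty}(\sigma_u(0),\sigma_v(s)),\qquad\text{so that}\qquad G_{uv}(s)\le e^{-\Delta|s|}.
\end{equation}
The matrix $G(s)$ is positive semidefinite. If $\psi_1$ is a real unit eigenvector of $H$ with eigenvalue $E_0+\Delta$, then $\phi=\psi_1/\psi$ has mean zero and variance one under $\psi^2$, and
\begin{equation}\label{eq:phi}
\pi_\infty[\phi(\sigma(s))\mid\sigma(0)]=e^{-\Delta s}\phi(\sigma(0))\qquad(s\ge0).
\end{equation}

\begin{lemma}\label{lem:q}
Let $q=(\gamma/(e^2K))^n$. Then $\psi(x)\ge q$ for all $x$. If $\ell\ge2/K$, then $q^2\le e^{\ell E_0}\cZ^{\xi\xi'}\le1$ for all ends.
\end{lemma}

\begin{proof}
We have $|F|\le nK$ and $|E_0|\le nK$. Keeping only the configurations with at most one kink on each line, we see that every entry of $e^{-(H-E_0)/K}$ is at least $e^{-2n}(\gamma/K)^n=q$. Hence $\psi(x)\ge q\sum_y\psi(y)\ge q$. Similarly,
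\[
e^{\ell E_0}\cZ^{\xi\xi'}\ge q^2\sum_{x,y}\langle x|e^{-(\ell-2/K)(H-E_0)}|y\rangle\ge q^2\Big(\sum_y\psi(y)\Big)^2\ge q^2 .
\]
The upper bound holds because $e^{-\ell(H-E_0)}$ has norm one.
\end{proof}

\subsection{Correlation inequalities}
The following facts hold for ferromagnetic Ising models on finite graphs. They pass to~\eqref{eq:gibbs} through the discretization described in the introduction, and then to $\pi_\infty$. Fixing a spin, a line or an end amounts to applying an infinite field of the corresponding sign. Below, $y$ and $z$ are points of $V\times\R$.
\begin{itemize}
\item (FKG, \cite[Chapter 3]{FV}) Increasing functions are positively correlated. The measure is stochastically increasing in the fields and in the ends.
\item (GKS, \cite[Chapter 3]{FV}) For nonnegative fields, expectations of products of spins are nonnegative, and nondecreasing in the couplings and fields. Changing the sign of some fields cannot increase the partition function. In particular $\cZ^{--}\le\cZ^{++}$ when $h\ge0$.
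\item (GHS, \cite{GHS}) For nonnegative fields, $\Cov(\sigma_y,\sigma_z)$ is nonincreasing in each field.
\item (Lebowitz, \cite{Leb}) If $h\ge0$, then with $m_y=\pi^{++}[\sigma_y]$ and $m'_y=\pi^{--}[\sigma_y]$,
\begin{equation}\label{eq:leb}
\pi^{++}[\sigma_y\sigma_z]-\pi^{--}[\sigma_y\sigma_z]\ge|m_ym'_z-m_zm'_y| .
\end{equation}
\item (Simon, \cite{Simon80}, applied with the separating set $V\times\{s\}$) If $h=0$, then for $s,s'>0$,
\begin{equation}\label{eq:simon}
G_{uv}(s+s')\le\sum_wG_{uw}(s)G_{wv}(s').
\end{equation}
\end{itemize}

\subsection{A single line}
An \emph{extended field} is a step function $g:\R\to[-\infty,\infty]$ that is finite exactly on a bounded interval $[a,b)$, and is constant on each side of it. Let $\rho_v[g]$ be the law of a line that equals the sign of $g$ outside $[a,b)$, and has weight
\[
\exp\Big(\int_a^bg(s)\sigma(s)\,ds\Big)\Gamma_v^{N(\sigma)}\,d\sigma .
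\]
Under $\pi^{\xi\xi'}_{[a,b]}$, the conditional law of $\sigma_v$ given the other lines is $\rho_v[g]$. Here $g=h_v+\sum_wJ_{vw}\sigma_w$ on $[a,b)$, and the signs of $g$ on the two sides are $\xi_v$ and $\xi'_v$. We write $D(\cdot\,\|\,\cdot)$ for relative entropy.

\begin{lemma}\label{lem:line}
Let $g$ and $g'$ be extended fields.
\begin{enumerate}[\upshape(i)]
\item If $g\le g'$ on $\R$, then $\rho_v[g]\preceq\rho_v[g']$. The two intervals need not coincide.
\item If $g$ and $g'$ have the same interval $[a,b)$ and agree outside it, then
\[
D(\rho_v[g]\,\|\,\rho_v[g'])\le\tfrac12\|g-g'\|_{L^1[a,b]}^2,\qquad\|\rho_v[g]-\rho_v[g']\|_\tv\le\tfrac12\|g-g'\|_{L^1[a,b]} .
\]
\item Suppose that $|g|\le K$ on an interval of length $\ell$, with $g=-\infty$ to its left and $g=+\infty$ to its right. Then $\rho_v[g][N^2]\le16R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Discretize both lines on the same mesh $\eta\Z$. This gives two Ising chains with the same ferromagnetic coupling and pointwise ordered fields, so they are stochastically ordered. Now let $\eta\to0$.

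(ii) Let $S=\int_a^b(g'-g)\sigma$ and $A(u)=\log\rho_v[g][e^{uS}]$. The relative entropy equals $A(1)-A(0)-A'(0)$. The second derivative $A''(u)$ is a variance of $S$, so it is at most $\|g-g'\|_{L^1[a,b]}^2$. This proves the first bound, and the second follows from Pinsker's inequality.

(iii) When $g$ vanishes on the interval, $N$ is Poisson with mean $\Gamma_v\ell$, conditioned to be odd. The field changes the density by a factor of at most $e^{2K\ell}$. Hence
\[
\rho_v[g][e^N]\le e^{2K\ell}\,\frac{\sinh(e\Gamma_v\ell)}{\sinh(\Gamma_v\ell)}\le e^{2K\ell}e^{1+(e-1)\Gamma_v\ell}\le e^{1+4K\ell}.
\]
The function $(1+\log y)^2$ is increasing and concave on $[1,\infty)$. By Jensen's inequality, the mean of $(1+N)^2$ is at most $(2+4K\ell)^2\le16R^2$.
\end{proof}

\subsection{The dynamics and monotonicity}
Let $P$ be the transition kernel of the Glauber dynamics. It is reversible with respect to the Gibbs distribution. By Lemma~\ref{lem:line}(i), two chains that update the same vertices can be coupled so that they stay ordered, provided that at each step their extended fields are ordered. Since $J\ge0$, this applies to two copies of the same chain with ordered initializations. In particular $P$ maps increasing functions to increasing functions.

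The next lemma converts closeness of magnetizations into closeness in total variation.

\begin{lemma}\label{lem:tv}
Fix any ends, let $\pi$ be the Gibbs distribution, and let $\bar J=\max_w\sum_vJ_{vw}\le K$. If $\nu\preceq\nu'$, then
\begin{equation}\label{eq:tv1}
\|\nu P^t-\nu'P^t\|_\tv\le\tfrac12\bar J\big(\nu'[M]-\nu[M]\big)+ne^{-t/n}.
\end{equation}
Consequently, for all $t,t'\ge0$,
\begin{equation}\label{eq:tv2}
\sup_x\|P^{t+t'}(x,\cdot)-\pi\|_\tv\le\bar J\osc(P^tM)+2ne^{-t'/n}.
\end{equation}
\end{lemma}

\begin{proof}
For~\eqref{eq:tv1} it suffices to treat point masses at $x\le x'$. Let $d_w=\|x'_w-x_w\|_{L^1[0,\ell]}$, so that $\sum_wd_w=M(x')-M(x)$. Update the same vertex in both chains, and couple the new lines so that they agree with maximal probability. Until the first failure, the chains differ only on lines that have not yet been updated. By Lemma~\ref{lem:line}(ii), the probability that the first failure occurs at step $j$ is at most
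\[
\frac1{2n}\sum_{v,w}J_{vw}d_w(1-1/n)^{j-1}.
\]
These bounds sum to at most $\frac12\bar J\sum_wd_w$. If there is no failure and every line has been updated, the chains agree. This proves~\eqref{eq:tv1}. For~\eqref{eq:tv2}, apply it with $\nu=P^t(\bot,\cdot)$, taking first $\nu'=P^t(x,\cdot)$ and then $\nu'=\pi$.
\end{proof}

\subsection{Constants}
The letters $C$ and $c$ denote positive constants whose value may change between occurrences. They are absolute in Sections~\ref{sec:wall}, \ref{sec:plus} and~\ref{sec:energy}. In Section~\ref{sec:gap} and Appendix~\ref{app:local} they may depend on $d$ and $\lambda$, except that exponents depend only on $d$.

\section{Mixing in the presence of a wall}\label{sec:wall}

In this section the ends are $(-,+)$. Theorem~\ref{thm:wall} will follow from a contraction property for increasing functions.

\begin{proposition}\label{prop:contract}
Let $T=\lceil2^{10}n^2R^4\rceil$. For every bounded measurable increasing function $f$,
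\[
\osc(P^{2T}f)\le\tfrac12\osc f .
\]
\end{proposition}

\subsection{The sliding chain}
Let $\delta=\ell/T$ and $a_j=\max(\ell-j\delta,0)$ for $0\le j\le2T$. Thus $a_0=\ell$, and $a_j=0$ for $j\ge T$. Let $v_1,\dots,v_{2T}$ be independent uniform vertices.

\begin{definition}\label{def:sliding}
The \emph{sliding chain} $(Y_j)_{j\le2T}$ starts with every line equal to $-1$ on $(-\infty,\ell)$ and to $+1$ on $[\ell,\infty)$. At step $j$ the line at $v=v_j$ is redrawn from $\rho_v[g]$, where
\[
g(s)=\begin{cases}-\infty,&s<a_j,\\ h_v+\sum_wJ_{vw}Y_{j-1,w}(s),&a_j\le s<a_j+\ell,\\ +\infty,&s\ge a_j+\ell .\end{cases}
\]
The other lines are left unchanged as functions on $\R$.
\end{definition}

Let $(X_j)$ be the Glauber dynamics on $[0,\ell]$ started from $\bot$, with the same sequence of vertices.

\begin{lemma}\label{lem:order}
The two chains can be coupled so that $Y_j\le X_j$ for all $j$.
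\end{lemma}

\begin{proof}
We have $Y_0=X_0$. Suppose that $Y_{j-1}\le X_{j-1}$, and compare the extended fields used at step $j$. For $s<a_j$, the field of $Y$ is $-\infty$. For $s\ge\ell$, the field of $X$ is $+\infty$. For $a_j\le s<\ell$ both are finite, because $a_j\ge0$, and they are ordered, because $J\ge0$. So the field of $Y$ is at most that of $X$ everywhere, and Lemma~\ref{lem:line}(i) applies.
\end{proof}

\subsection{The moving frame}
Let $\tau_w(j)$ be the last step $i\le j$ with $v_i=w$, or $0$ if there is none. We translate each line back by the position that the interval had when that line was drawn:
\[
\widetilde Y_{j,w}(s)=Y_{j,w}\big(s+a_{\tau_w(j)}\big).
\]
Then $\widetilde Y_j$ is a configuration on $[0,\ell]$ with ends $(-,+)$. It differs from $\widetilde Y_{j-1}$ only on the line $v_j$, and $\widetilde Y_0=\top$.

\begin{lemma}\label{lem:frame}
The law of $\widetilde Y_{2T}$ is within total variation distance $1/4$ of $P^{2T}(\top,\cdot)$.
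\end{lemma}

\begin{proof}
Let $\mathbb Q$ be the law of the sequence $(v_j,\widetilde Y_j)_{j\le2T}$. Let $\mathbb P$ be the law of the corresponding sequence for the Glauber dynamics started from $\top$. We bound $D(\mathbb Q\,\|\,\mathbb P)$.

Let $A_{j,w}=j-\tau_w(j-1)$ be the age of line $w$ at step $j$, and put
\[
r_{j,w}=a_{\tau_w(j-1)}-a_j,\qquad\text{so that}\qquad0\le r_{j,w}\le\delta A_{j,w}.
\]
The law of a single line commutes with translations. Hence under $\mathbb Q$, given the past and $v_j=v$, the new line $\widetilde Y_{j,v}$ has law $\rho_v[g_j]$. Here $g_j$ is $-\infty$ to the left of $[0,\ell)$, is $+\infty$ to its right, and on this interval equals
\[
g_j(s)=h_v+\sum_wJ_{vw}Y_{j-1,w}(s+a_j)=h_v+\sum_wJ_{vw}\widetilde Y_{j-1,w}(s-r_{j,w}).
\]
Under $\mathbb P$, given the same history, the new line has law $\rho_v[g_j^0]$, where $g^0_j$ is given by the last formula with every $r_{j,w}$ replaced by $0$.

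Translating a line with $N$ kinks by $r$ changes it by at most $2rN$ in $L^1(\R)$. Write $N_{j,w}=N(\widetilde Y_{j-1,w})$. By Lemma~\ref{lem:line}(ii) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:step}
D(\rho_v[g_j]\,\|\,\rho_v[g^0_j])\le\frac12\Big(2\delta\sum_wJ_{vw}A_{j,w}N_{j,w}\Big)^2\le2\delta^2K\sum_wJ_{vw}A_{j,w}^2N_{j,w}^2 .
\end{equation}
Each line of $\widetilde Y_{j-1}$ is either an initial line, which has one kink, or was drawn from a law covered by Lemma~\ref{lem:line}(iii). So under $\mathbb Q$, conditionally on the whole sequence of vertices, $N_{j,w}^2$ has mean at most $16R^2$. The age $A_{j,w}$ is independent of $v_j$ and is dominated by a geometric variable with mean $n$, so $\E[A_{j,w}^2]\le2n^2$. The mean of~\eqref{eq:step} is therefore at most $64\delta^2K^2n^2R^2$. The chain rule for relative entropy gives
\[
D(\mathbb Q\,\|\,\mathbb P)\le2T\cdot64\,\frac{K^2\ell^2}{T^2}\,n^2R^2\le\frac{128n^2R^4}{T}\le\frac18 .
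\]
The lemma follows from Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contract}]
With probability at least $1-ne^{-T/n}\ge3/4$, every vertex is updated at some step after $T$. On this event $a_{\tau_w(2T)}=0$ for all $w$, so $\widetilde Y_{2T}=Y_{2T}\le X_{2T}$ by Lemma~\ref{lem:order}. Together with Lemma~\ref{lem:frame}, this yields
\[
P^{2T}f(\bot)=\E[f(X_{2T})]\ge\E[f(\widetilde Y_{2T})]-\tfrac14\osc f\ge P^{2T}f(\top)-\tfrac12\osc f .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Each $P^tM$ is increasing, so Proposition~\ref{prop:contract} can be iterated. It gives $\osc(P^{2kT}M)\le2^{-k}\cdot2n\ell$. By~\eqref{eq:tv2}, the distance to stationarity after $2kT+t'$ steps is at most $2^{1-k}nR+2ne^{-t'/n}$. Take $k=\lceil\log_2(4nR/\epsilon)\rceil$ and $t'=\lceil n\log(4n/\epsilon)\rceil$.
\end{proof}

\section{Mixing with plus ends given a gap}\label{sec:plus}

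In this section we prove Theorem~\ref{thm:plus}. Here $P$ is the dynamics on $[0,\ell]$ with ends $(+,+)$, and $\pi=\pi^{++}$. We bound the chain from below by a wall on a longer interval. This lower bound also gives convergence from a warm start, and annealing in a uniform field then handles the chain started from $\top$.

\subsection{Relaxation from below}
Let $\widehat\pi=\pi_\infty(\,\cdot\mid\sigma(\ell)=+)$, viewed as a law on configurations on $[0,\ell]$. The first lemma holds for all fields and all $\ell$.

\begin{lemma}\label{lem:erase}
Let $\epsilon\in(0,1)$, $B=\Delta^{-1}\log(8/(\epsilon q^2))$ and $R'=R+KB$. For $t\ge Cn^2R'^4\log(nR'/\epsilon)$, every $x$, and every increasing $f$ with values in $[0,1]$,
\[
P^tf(x)\ge\widehat\pi[f]-\epsilon .
\]
\end{lemma}

\begin{proof}
Run the dynamics on $[-B,\ell]$ with ends $(-,+)$ from its lowest configuration. The chain with plus ends has extended fields equal to $+\infty$ outside $[0,\ell)$. So by Lemma~\ref{lem:line}(i), it can be coupled to stay above the wall chain. By Theorem~\ref{thm:wall}, the wall chain at time $t$ is within $\epsilon/2$ of $\pi^{-+}_{[-B,\ell]}$.

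On $[0,\ell]$, the density of $\pi^{-+}_{[-B,\ell]}$ with respect to $\widehat\pi$ is proportional to
\[
\frac{e^{BE_0}\langle-|e^{-BH}|\sigma(0)\rangle}{\psi(-)\psi(\sigma(0))}.
\]
By~\eqref{eq:spectral} and Lemma~\ref{lem:q}, this ratio is within $q^{-2}e^{-\Delta B}=\epsilon/8$ of $1$. The two laws are therefore within $\epsilon/2$ in total variation.
\end{proof}

\begin{lemma}\label{lem:halfline}
If $h\ge0$, then $\pi[\sigma_v(s)]-\widehat\pi[\sigma_v(s)]\le ne^{-\Delta s}$ for all $v$ and all $s\in[0,\ell]$.
\end{lemma}

\begin{proof}
On $[0,\ell]$, the law $\pi$ is obtained from $\widehat\pi$ by conditioning the $n$ spins $\sigma_u(0)$ to equal $+1$. Impose these conditions one at a time. Conditioning on $\sigma_u(0)=+1$ changes the mean of $\sigma_v(s)$ by
\[
\frac{\Cov(\sigma_u(0),\sigma_v(s))}{1+\E[\sigma_u(0)]},
\]
computed in the current measure. The denominator is at least $1$ by GKS. The numerator is at most $G_{uv}(s)\le e^{-\Delta s}$ by GHS and~\eqref{eq:G}.
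\end{proof}

Apply Lemma~\ref{lem:erase} to $f=(1+\sigma_v(s))/2$ for $s\ge\ell/2$, and combine it with Lemma~\ref{lem:halfline}. The dynamics is symmetric under $s\mapsto\ell-s$, which takes care of $s<\ell/2$. Integrating over $s$ and summing over $v$, we obtain, for $h\ge0$ and $t$ as in Lemma~\ref{lem:erase},
\begin{equation}\label{eq:below}
P^tM(x)\ge\pi[M]-n\ell\big(ne^{-\Delta\ell/2}+2\epsilon\big)\qquad\text{for all }x .
\end{equation}

\subsection{Relaxation from above}\label{sec:anneal}
We will use~\eqref{eq:below} in the presence of an additional uniform field, so we need to know that such a field does not close the gap. The argument is due to Simon~\cite{Simon73}.

\begin{lemma}\label{lem:gapmono}
If $\max_{u,v}G_{uv}(s)\le e^{-\alpha s}$ along a sequence $s\to\infty$, then $\Delta\ge\alpha$. Consequently, $\Delta$ is nondecreasing in $h$ on the set $h\ge0$.
\end{lemma}

\begin{proof}
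Let $S(x)=b\sum_vx_v$, with $b$ so large that $S+\phi$ and $S-\phi$ are increasing. By FKG, $(S+\phi)(\sigma(0))$ and $(S-\phi)(\sigma(s))$ are positively correlated under $\pi_\infty$. The cross terms cancel by reversibility. By~\eqref{eq:phi}, what remains is
\[
e^{-\Delta s}\le b^2\sum_{u,v}G_{uv}(s).
\]
This proves the first claim. The second follows from the first, GHS and~\eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Let $\theta_0=n\ell K^2$, $k=\lceil2n\ell\theta_0\rceil$ and $\theta_j=\theta_0(1-j/k)$ for $0\le j\le k$. Note that $k+1\le3n^2R^2$. Let $\pi_j$ and $P_j$ be the Gibbs distribution and the dynamics with plus ends and fields $h_v+\theta_j$. Thus $\pi_k=\pi$ and $P_k=P$. Put $\epsilon=(nR)^{-12}$, so that $e^{-\Delta\ell/2}\le\epsilon$.

By Lemma~\ref{lem:gapmono}, each of these systems has gap at least $\Delta\ge1/\ell$. Its parameter $K$ is at most $nRK$. So for each of them, the length $B$ in Lemma~\ref{lem:erase} is at most $Cn\ell\log(nRK/\gamma)$. By~\eqref{eq:below}, there is $t\le(nR\log(eK/\gamma))^C$ such that
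\begin{equation}\label{eq:belowj}
P_j^tM(x)-\pi_j[M]+3n^2\ell\epsilon\ge0\qquad\text{for all $x$ and $j$}.
\end{equation}

Let $\nu_0$ be the point mass at $\top$, and let $\nu_j=\pi_{j-1}$ for $j\ge1$. We claim that
\begin{equation}\label{eq:warm}
\nu_j\succeq\pi_j\qquad\text{and}\qquad\frac{d\nu_j}{d\pi_j}\le e .
\end{equation}
The domination follows from FKG. For $j\ge1$, the density is proportional to $e^{\theta_0M/k}$, and $|\theta_0M/k|\le1/2$. For $j=0$ we need a lower bound on $\pi_0(\top)$. Since $h\ge0$, the function $F$ is largest at the all-plus vector. Replacing $F$ by this maximum decouples the lines, and gives
\[
\frac1{\pi_0(\top)}\le\prod_v\langle+|e^{\ell(\Gamma_v\sX+\theta_0\sZ-\theta_0)}|+\rangle\le\exp\Big(n\ell\big(\sqrt{\theta_0^2+K^2}-\theta_0\big)\Big)\le e^{1/2}.
\]
This proves~\eqref{eq:warm}.

The nonnegative function in~\eqref{eq:belowj} has mean $3n^2\ell\epsilon$ under $\pi_j$. By~\eqref{eq:warm}, its mean under $\nu_j$ is at most $e$ times as large. Hence $\nu_jP_j^t[M]-\pi_j[M]\le6n^2\ell\epsilon$. Also $\nu_jP_j^t\succeq\pi_j$. Since $\bar J\le K$ does not depend on $j$, the bound~\eqref{eq:tv1} shows that for $t_1=t+\lceil n\log(1/\epsilon)\rceil$,
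\[
\|\nu_jP_j^{t_1}-\pi_j\|_\tv\le3n^2K\ell\epsilon+n\epsilon\le4n^2R\epsilon .
\]
By the triangle inequality, the annealed law $\mu=\nu_0P_0^{t_1}P_1^{t_1}\cdots P_k^{t_1}$ satisfies
\[
\|\mu-\pi\|_\tv\le12n^4R^3\epsilon .
\]

All the additional fields are nonnegative. So the annealed chain dominates the chain $P$ run from $\top$ for the same number of steps, $t_2=(k+1)t_1$. Therefore
\[
P^{t_2}M(\top)\le\mu[M]\le\pi[M]+24n^5R^3\ell\epsilon .
\]
The bound~\eqref{eq:belowj} with $j=k$ remains true at all later times. Combining the two bounds,
\[
K\osc(P^{t_2}M)\le27n^5R^4\epsilon\le27R^{-8}<\tfrac18 .
\]
By~\eqref{eq:tv2}, $\tmix\le t_2+\lceil n\log(16n)\rceil$.
\end{proof}

\section{A polynomial gap at every temperature}\label{sec:gap}

In this section $d\ge3$, $V=\Lambda_L$ and $n=L^{d-1}$. The plus phase $\pi^+$ is the stochastically decreasing limit of the ground-state processes with plus lateral boundary, along boxes that increase to $\Z^{d-1}$. Let $m_*=\pi^+[\sigma_0(0)]$. We first bound truncated correlations by a power law, at all temperatures. This alone does not give a gap, because a low-lying state could have a tiny amplitude in $G$. We exclude such a state by Simon's inequality when $m_*=0$, and by Lebowitz's inequality when $m_*>0$.

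\subsection{A power-law bound on truncated correlations}
The following is a form of the infrared bound; compare~\cite{Bj}.

\begin{lemma}\label{lem:ir}
There is $C_d$, depending only on $d$, such that with plus lateral boundary condition
\[
G_{uv}(s)\le C_d\,\lambda^{-3/4}|s|^{-1/2}\qquad\text{for all }\lambda,L,u,v,s .
\]
\end{lemma}

\begin{proof}
Since $G(s)$ is positive semidefinite, we may take $u=v$. Consider first the ground-state process on a large torus $\mathbb T=(\Z/2N\Z)^{d-1}$, in a uniform field $\theta>0$. For $k$ in the dual torus, let $\widehat\sZ_k=|\mathbb T|^{-1/2}\sum_we^{ik\cdot w}\sZ_w$. Let $\varrho_k$ be the spectral measure of $H-E_0$ for the vector $\widehat\sZ_k\psi$, restricted to $(0,\infty)$. By translation invariance,
\[
G^{\mathbb T}_{vv}(s)=\frac1{|\mathbb T|}\sum_k\int e^{-E|s|}\varrho_k(dE).
\]
The quantity $2\int E^{-1}\varrho_k(dE)$ is the susceptibility at wave vector $k$. For $k\ne0$ it is at most $(2\lambda\sum_i(1-\cos k_i))^{-1}$. This is the Gaussian domination bound of~\cite{FSS,DLS}, which holds for any single-site measure and hence in a uniform field. For $k=0$ it is the derivative of the magnetization per site in $\theta$. That magnetization is concave on $\theta\ge0$ by GHS and takes values in $[0,1]$, so its derivative is at most $1/\theta$.

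Next, let $x^w$ denote $x$ with the spin at $w$ flipped. This flip changes $\widehat\sZ_k$ by $2|\mathbb T|^{-1/2}$ in modulus. So for every $k$,
\[
\int E\,\varrho_k(dE)=\frac12\sum_{x,w}\psi(x)\psi(x^w)\frac4{|\mathbb T|}\le2 .
\]
Using $e^{-E|s|}\le(E|s|)^{-1/2}$ and H\"older's inequality,
\[
\int e^{-E|s|}\,d\varrho_k\le|s|^{-1/2}\Big(\int E^{-1}\,d\varrho_k\Big)^{3/4}\Big(\int E\,d\varrho_k\Big)^{1/4}.
\]
Since $d-1\ge2$, the sums $|\mathbb T|^{-1}\sum_{k\ne0}|k|^{-3/2}$ are bounded. The term $k=0$ vanishes as $N\to\infty$. Hence $\limsup_NG^{\mathbb T}_{vv}(s)\le C_d\lambda^{-3/4}|s|^{-1/2}$.

Fixing all lines outside $\Lambda_L$ to $+1$ can only decrease the covariance, by GHS. So the same bound holds in $\Lambda_L$ with plus lateral boundary and field $\theta$. Finally let $\theta\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap} when $m_*=0$}
Let $G^0$ be the covariance~\eqref{eq:G} in $\Lambda_L$ with $h=0$. By GKS, $G^0_{uv}(s)$ is at most the mean of $\sigma_u(0)\sigma_v(s)$ in any larger box with plus lateral boundary. Letting that box increase to $\Z^{d-1}$ and using Lemma~\ref{lem:ir}, we obtain
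\[
G^0_{uv}(s)\le Cs^{-1/2}+m_*^2=Cs^{-1/2}.
\]
So for some $s_0\le Cn^2$, all entries of $G^0(s_0)$ are at most $1/(2n)$. By~\eqref{eq:simon}, all entries of $G^0(js_0)$ are then at most $2^{-j}$. By Lemma~\ref{lem:gapmono}, the gap at $h=0$ is at least $(\log2)/s_0\ge cn^{-2}$, and the same is true of $\Delta_L^+$.\qed

\subsection{Proof of Theorem~\ref{thm:gap} when $m_*>0$}
Fix $\ell\ge2$, and compare the ends $(+,+)$ and $(-,-)$, both with plus lateral boundary. Let $m_v(s)$ and $m'_v(s)$ be the respective means of $\sigma_v(s)$. By FKG, $m_v(s)\ge\max(m_*,m'_v(s))$. Let
\[
U(\sigma)=\sum_{\{u,v\}}\int_0^\ell\sigma_u(s)\sigma_v(s)\,ds .
\]
Here the sum is over the edges of $\Z^{d-1}$ that meet $\Lambda_L$, and the lines outside $\Lambda_L$ equal $+1$. The exponent in~\eqref{eq:gibbs} is $\lambda U$. The first step follows~\cite{LP}: wherever the ends have an effect, there is a cost in energy.

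\begin{lemma}\label{lem:energylower}
We have
\[
\pi^{++}[U]-\pi^{--}[U]\ge m_*^2\int_0^\ell\max_v\big(m_v(s)-m'_v(s)\big)\,ds .
\]
\end{lemma}

\begin{proof}
Fix $s$ and put $r_v=m'_v(s)/m_v(s)$. Outside $\Lambda_L$ we have $r_v=1$. By~\eqref{eq:leb}, the edge $\{u,v\}$ contributes at least $m_*^2|r_u-r_v|$ to the integrand of the left-hand side. Summing along a path from a vertex $w$ to the outside of $\Lambda_L$, we see that the integrand is at least $m_*^2(1-r_w)\ge m_*^2(m_w(s)-m'_w(s))$.
\end{proof}

The second step says that this cost is sublinear in $\ell$. If it were not, a slight decrease of $\lambda$ would make $\cZ^{--}$ exceed $\cZ^{++}$.

\begin{lemma}\label{lem:energyupper}
We have $\pi^{++}[U]-\pi^{--}[U]\le Cn^2\ell^{3/4}$.
\end{lemma}

\begin{proof}
Let $A_+=\log\cZ^{++}$ and $A_-=\log\cZ^{--}$, as functions of the coupling. Their first and second derivatives are the means and variances of $U$. The functions $2(d-1)M\pm U$ are both increasing, so FKG gives $\Var U\le4(d-1)^2\Var M$. By GHS, covariances under $\pi^{++}$ are at most those under $\pi_\infty$. So Lemma~\ref{lem:ir} shows that on $[\lambda/2,\lambda]$,
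\[
A_+''\le Cn^2\int_0^\ell\!\!\int_0^\ell|s-s'|^{-1/2}\,ds\,ds'\le Cn^2\ell^{3/2}.
\]
The function $A_-$ is convex, and $A_-\le A_+$ by GKS. Hence for $0<\delta\le\lambda/2$,
\[
A_-(\lambda)-\delta A_-'(\lambda)\le A_-(\lambda-\delta)\le A_+(\lambda-\delta)\le A_+(\lambda)-\delta A_+'(\lambda)+C\delta^2n^2\ell^{3/2}.
\]
By Lemma~\ref{lem:q}, $A_+(\lambda)-A_-(\lambda)\le2\log(1/q)\le Cn$. Therefore
\[
A_+'(\lambda)-A_-'(\lambda)\le Cn/\delta+C\delta n^2\ell^{3/2}.
\]
Take $\delta=\frac12\lambda\ell^{-3/4}$.
\end{proof}

By these two lemmas, there is $s\in(0,\ell)$ with $\sum_v(m_v(s)-m'_v(s))\le Cn^3\ell^{-1/4}$. Choose $\ell=C'n^{12}$, with $C'$ so large that this sum is at most $1/2$.

For any ends we have $\pi^{--}\preceq\pi^{\xi\xi'}\preceq\pi^{++}$. Under a monotone coupling of $\pi^{--}$ and $\pi^{\xi\xi'}$, the two values of $\sigma(s)$ differ with probability at most $\frac12\sum_v(m_v(s)-m'_v(s))\le\frac14$. So the laws of $\sigma(s)$ for any two choices of ends are within $1/2$ in total variation. The law of $\sigma(s)$ under $\pi_\infty(\,\cdot\mid\sigma(0)=x)$ is a mixture of such laws, so these conditional laws are also within $1/2$ of one another. Applying~\eqref{eq:phi} at a maximizer and at a minimizer of $\phi$ gives $e^{-\Delta_L^+s}\le1/2$. Thus $\Delta^+_L\ge(\log2)/\ell\ge cn^{-12}$.\qed

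\subsection{Proof of Theorem~\ref{thm:main}}
In the lattice model $K=1+2(d-1)\lambda$ and $\gamma=1$. Part (a) is Theorem~\ref{thm:wall} with $n=L^{d-1}$ and $R=O(L)$.

In part (b) we have $\ell\ge n^{13}$, so Theorem~\ref{thm:gap} gives $\Delta^+_L\ell\ge c\ell^{1/13}$. For large $L$ this exceeds $24\log(nR)$, and Theorem~\ref{thm:plus} applies.

For part (c), apply Lemma~\ref{lem:erase} with $\epsilon=e^{-L}$. By Theorem~\ref{thm:gap}, the length $B$ is polynomial in $L$. The first assertion follows because $\widehat\pi\succeq\pi_\infty\succeq\pi^+$ on $\Lambda_L\times[0,L]$. If there is a mass gap, then $\Delta_L^+L\ge24\log(nR)$ for large $L$, and Theorem~\ref{thm:plus} gives the second assertion.\qed

\section{Application to general graphs: ground-state energies}\label{sec:energy}

We now prove Theorem~\ref{thm:energy}. Until the last subsection, all $\Gamma_v$ are positive.

\subsection{Simulating the dynamics}
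Fix a mesh $\eta$ that divides $\ell$, and store only the values of the lines at multiples of $\eta$. To update a line, replace the other lines by their piecewise constant interpolations. Given these, the values of the new line on the mesh form a one-dimensional Ising chain. Its transfer matrices are exponentials of explicit $2\times2$ matrices, so it can be sampled to any inverse polynomial accuracy in polynomial time.

Interpolation changes a line with $N$ kinks by at most $2\eta N$ in $L^1$. By Lemma~\ref{lem:line}(ii) and (iii), $t$ steps of this procedure can be coupled with the exact wall dynamics, started from $\bot$, so that the mesh values agree except with probability $4\eta KRt$. Under $\pi^{-+}$, computing $\int_0^\ell F$ from the mesh values causes an expected error of at most $8\eta nKR$. Both errors are negligible when $1/\eta$ is a large enough polynomial. By Theorem~\ref{thm:wall}, we can therefore sample from $\pi^{-+}$, to inverse polynomial accuracy, in time polynomial in the input length and $R$.

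\subsection{The partition function}
For $u\in[0,1]$, let $A(u)=\log\cZ^{-+}$ for the model with $F$ replaced by $uF$. Then $A(0)=\sum_v\log\sinh(\Gamma_v\ell)$. The derivative $A'(u)$ is the mean of $\int_0^\ell F$ in that model. It is nondecreasing in $u$, and $|\int_0^\ell F|\le nR$. Hence
\[
\Big|A(1)-A(0)-\frac1m\sum_{j=1}^mA'(j/m)\Big|\le\frac{2nR}m .
\]
Each of these models is ferromagnetic, so the sampler applies to it. Take $m=\lceil8nR/\epsilon\rceil$. By Hoeffding's inequality, $\poly(n,R,1/\epsilon)$ samples suffice to estimate every $A'(j/m)$ to within $\epsilon/4$, with probability at least $3/4$. This determines $A(1)$ to within $\epsilon/2$ and proves part (a).

\subsection{The ground state}
Under $\pi^{-+}$, the probability that $\sigma(\ell/2)=x$ is proportional to
\[
\langle-|e^{-\ell H/2}|x\rangle\,\langle x|e^{-\ell H/2}|+\rangle .
\]
By~\eqref{eq:spectral} and Lemma~\ref{lem:q}, this is proportional to $\psi(x)^2(1+\zeta_x)(1+\zeta'_x)$, where $|\zeta_x|$ and $|\zeta'_x|$ are at most $q^{-2}e^{-\Delta\ell/2}$. The quantity $\log(1/q)$ is polynomial in the input length. Part (b) follows by taking $\ell=C\Delta_0^{-1}\log(2/(\epsilon q))$ and a mesh that contains $\ell/2$.

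\subsection{The ground-state energy}
We may assume that $\epsilon\le K$. Conjugation by $\sZ_v$ changes the sign of $\Gamma_v$ and nothing else, so we may also assume that $\Gamma\ge0$. Replace each $\Gamma_v$ by $\max(\Gamma_v,\epsilon/(3n))$. This changes $E_0$ by at most $\epsilon/3$, and ensures that $\log(1/q)\le Cn\log(3nK/\epsilon)$. Take $\ell=6\epsilon^{-1}\log(1/q)$, which exceeds $2/K$. Lemma~\ref{lem:q} gives
\[
\Big|E_0+\frac1\ell\log\cZ^{-+}\Big|\le\frac{2\log(1/q)}\ell=\frac\epsilon3 .
\]
Since $\epsilon\ell\ge3$, it suffices to compute $\log\cZ^{-+}$ to within $\pm1$. Part (a) does this in the required time. This completes the proof of Theorem~\ref{thm:energy}.\qed

\appendix

\section{Local updates}\label{app:local}

Consider the lattice model with an integer $\ell\ge2$. The \emph{local dynamics} resamples each segment $\{v\}\times[k-1,k+1]$, for $1\le k<\ell$, at rate one. We show that its relaxation time is at most $C\tmix/n$, where $\tmix$ refers to the dynamics studied above.

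Write $\Var_S$ for the conditional variance given the configuration outside $S$. The reversible kernel $P$ has spectral gap at least $c/\tmix$~\cite{RR}. In other words,
\[
\Var_\pi f\le\frac{C\tmix}n\sum_v\pi\big[\Var_{\{v\}\times[0,\ell]}f\big].
\]
So it suffices to show that for a single line with law $\rho$, in a field bounded by $K$,
\[
\Var_\rho f\le C\sum_k\rho\big[\Var_{[k-1,k+1]}f\big].
\]

Let $\bar f$ be the conditional mean of $f$ given the values of the line at the integers. Given these values, the unit segments are independent, so
\[
\Var_\rho f\le\Var_\rho\bar f+\sum_k\rho\big[\Var_{[k,k+1]}f\big].
\]
Each term of the sum only increases when the segment is enlarged to one of length two. The values at the integers form a one-dimensional Ising chain, whose couplings and fields are bounded in terms of $K$. The single-site dynamics of such a chain has a spectral gap bounded below uniformly in its length~\cite{Martinelli}. Finally, by Jensen's inequality, the mean conditional variance of $\bar f$ in the coordinate $k$ is at most $\rho[\Var_{[k-1,k+1]}f]$. This bounds $\Var_\rho\bar f$ and proves the claim.

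\end{document}
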